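\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\dd}{\,\mathrm d}

\title{A mean field limit for Coulomb point particles\\ on logarithmically short time intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Whether the Vlasov--Poisson equation follows from Newton's equations for $N$ point charges in three dimensions is a long-standing question. Existing derivations weaken the singularity, cut it off, add noise, or require data that are monokinetic or close to equilibrium. We treat the unmodified system, repulsive or attractive, with independent initial data. With probability tending to one, the particles follow the Vlasov--Poisson characteristics on the time interval $[0,(\log N)^{-100}]$, with a root mean square error of order $N^{-1/2}$ up to logarithms. The interval thus falls short of a fixed one by a power of the logarithm, while the error is smaller than every power of its length. The main tool is a system of coordinates in which all close encounters are prescribed. It turns an unstable initial value problem into a stable boundary value problem and yields a bound on the joint density of the encounter parameters.
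\end{abstract}

\section{Introduction}

The Vlasov--Poisson equation is the standard model for collisionless plasmas and stellar systems. It is expected to describe $N$ point particles with pair force $\pm x/(N|x|^3)$ and independent initial data when $N$ is large. For Lipschitz forces the corresponding statement is classical \cite{BH,Dob}, but for the Coulomb force in three dimensions it is open. Neiss and Pickl \cite{NP} proposed to approach such limits through a square root of the density and the counting methods of quantum mechanics. They carried this out for regular potentials and named singular interactions as the goal.

Progress towards that goal has taken several forms. Bounded forces are treated in \cite{JW}. Deterministic systems with forces of size $|x|^{-\gamma}$ in three dimensions are covered for $\gamma<1$ in \cite{HJ}, for $\gamma<3/2$ in \cite{BDJ}, and for $\gamma$ up to about $1.67$ in \cite{DJ2d}. The last paper also settles the Coulomb case in the plane. With a vanishing noise all $\gamma<2$ are allowed \cite{NN}, and with a fixed noise the repulsive Coulomb force can be treated for short times \cite{FW}. Without noise, the Coulomb force is accessible for monokinetic data \cite{Ser}, in the linear regime around equilibrium \cite{DJeq}, or after a cutoff. The cutoff radius has been reduced from about $N^{-1/3}$ \cite{LP} to about $N^{-5/12}$ \cite{FP}. These cutoff results do not transfer to the exact system even for short times, because typical initial data already contain pairs at distance $N^{-2/3}$.

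\medskip\noindent
In this paper we keep the exact force and use neither cutoff nor noise. Theorem \ref{thm:main} states that, with probability tending to one, the particles $Z_a$ and the mean field characteristics $\bar Z_a$ with the same initial data satisfy
\[
\frac1N\sum_{a=1}^N\ \sup_{t\le T}|Z_a(t)-\bar Z_a(t)|^2\le\frac{(\log N)^{15}}{N},\qquad T=(\log N)^{-100}.
\]
To our knowledge this is the first estimate of its kind for the unmodified three-dimensional system and general smooth data. It does not solve the problem on a fixed time interval. Since $T\to0$, its content lies in the accuracy: the mean field changes velocities by an amount of order $T$, and the error is smaller than any power of $T$.

The short-distance difficulties are already present on this time scale. An encounter at distance $b$ converts a displacement $\delta$ into a velocity change of about $\delta/(Nb^2)$. One expects about $TN$ encounters with $b\le N^{-1/2}$, and the closest of them amplify by almost $N$. It is therefore hard to exclude that, through the long-range force, particles steer each other into ever closer encounters.

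We avoid following this instability. The strong encounters form a graph with small components. Along a spanning forest of this graph we use the relative positions \emph{at the encounter times} as coordinates, in place of initial positions. A perturbation that fixes these coordinates vanishes where the force is singular, and the linearized equations become a contraction. We can then replace a few particles by prescribed sources and compare the phase space volumes before and after. This bounds the joint density of their encounter parameters (Theorem \ref{thm:density}), and the bound in turn shows that the graph keeps its simple structure.

Several ingredients have precedents. The comparison with independent mean field trajectories follows \cite{BP,LP}, and particles with close encounters are treated separately in \cite{Grass,FP}. Collision trees with their parameters as integration variables go back to Lanford \cite{Lan}. Replacing particles by sources is the cavity idea of spin glass theory \cite{MPV}, and our formula for the variation of a Jacobian is of Gel'fand--Yaglom type \cite{GY}. The use of encounter coordinates for the whole system, to control the long-range back reaction, appears to be new.

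\medskip\noindent
Section \ref{sec:hier} introduces the dynamical systems and the coordinates that relate them. Section \ref{sec:wp} studies the boundary value problem up to a stopping time and proves the density bound. Section \ref{sec:mf} shows that the stopping time is unlikely to occur before $T$ and ends with the main theorem. Remark \ref{rmk:scope} explains what prevents the argument from reaching a fixed time.

\section{Hierarchy of equations}\label{sec:hier}

Throughout, $K(x)=\pm x/|x|^3$ on $\R^3$, with either sign. The initial density satisfies
\begin{equation}\label{init}\tag{Init}
f_0=|\alpha_0|^2,\qquad \alpha_0\in C^1_c(\R^6),\qquad \|\alpha_0\|_{L^2}=1 .
\end{equation}
We fix $R\ge1$ such that $f_0$ is supported in $\{|x|\le R,\ |v|\le R\}$.

\subsection{Overview of dynamical systems}

\subsubsection{Newtonian system}

The initial configuration $\omega=(x_a,v_a)_{a\le N}$ has law $\PP=f_0^{\otimes N}$, and $Z_a=(X_a,V_a)$ solves
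\begin{equation}\label{nw}\tag{Nw}
\dot X_a=V_a,\qquad \dot V_a=\frac1N\sum_{b\ne a}K(X_a-X_b),\qquad Z_a(0)=(x_a,v_a).
\end{equation}
For a pair $e=ab$ we write $X_e=X_a-X_b$, and likewise $V_e$, $x_e$, $v_e$. The \emph{initial} relative speed is $u_e=|v_e|\le2R$.

\subsubsection{Vlasov--Poisson system}

The effective equation is
\begin{equation}\label{vp}\tag{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\int f\dd v,\qquad f(0)=f_0 .
\end{equation}
For nonnegative $f_0\in C^1_c$ and either sign it has a unique global classical solution, and $\int f\dd v$, $E$ and $\nabla_xE$ are bounded on $[0,1]\times\R^3$ \cite{Pf,Rein}. We denote by $\bar Z_a=(\bar X_a,\bar V_a)$ the characteristic starting at $(x_a,v_a)$. The $\bar Z_a(t)$ are independent with law $f(t)$.

\subsubsection{Cavity system}

Given a set $S$ of labels and curves $Y_a$, $a\in S$, the remaining particles may be moved in the field of these prescribed sources:
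\begin{equation}\label{cav}\tag{Cav}
\ddot X'_j=\frac1N\sum_{k\notin S,\ k\ne j}K(X'_j-X'_k)+\frac1N\sum_{a\in S}K(X'_j-Y_a),\qquad j\notin S.
\end{equation}

\subsection{Relation of ensembles}

We compare \eqref{nw} with \eqref{vp} at equal initial data. We compare \eqref{nw} with \eqref{cav} at equal values of the following coordinates.

\begin{defn}[Pinned forest]
A \textbf{pinned forest} $\cF$ on $S$ is a forest with vertex set $S$, together with a time $t_e\ge0$ for each edge. Each tree is rooted at its smallest label $r$. The \textbf{pinned coordinates} of a solution are
\[
\fz_\cF=\big((x_r,v_r)_{r},\ (\zeta_e,v_e)_{e}\big)\in\R^{6|S|},\qquad \zeta_e=X_e(t_e).
\]
For $a\ne b$ in the same tree we put $d_{ab}(s)=\max_e|s-t_e|$, where $e$ runs over the path from $a$ to $b$.
\end{defn}

\noindent
We fix $p\ge100$ and set
\[
T=(\log N)^{-p},\qquad \eta=T^{1/3},\qquad \ell=\lceil\log N\rceil,\qquad \rho=N^{-1/2},\qquad D=\ell^7\rho .
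\]
Then $\ell^{30}\eta\to0$, and $N$ is always assumed large. Constants $c,C>0$ depend only on $\alpha_0$. We write $K_\rho(x)=\pm x/(|x|\vee\rho)^3$. An elementary computation gives
\begin{equation}\label{lip}
|K_\rho(x)-K_\rho(y)|\le4|x-y|\big((|x|\vee\rho)^{-3}+(|y|\vee\rho)^{-3}\big),
\end{equation}
and the same holds for $K$ with $\rho$ replaced by $0$. The kernel $K_\rho$ only serves to measure sums. It never enters the dynamics.

\section{Well-posedness of the pinned problem}\label{sec:wp}

The quantities in the next definition depend on a time $t>0$, which we call the \emph{horizon}.

\begin{defn}[Encounter graph]
For a pair $e$ let $w_e(s)=N^{-1}|X_e(s)|^{-3}$ and
\[
A_e=\int_0^tw_e\dd s,\quad \bar t_e=\frac1{A_e}\int_0^ts\,w_e\dd s,\quad \kappa_e=\frac1N\int_0^t\frac{\mathrm ds}{|X_e|^{2}},\quad \lambda_e=\Big(1\vee\frac{A_e}{u_e}\Big)^{1/2}.
\]
The graph $\cE(t)$ consists of the pairs with $A_e>u_e$. Its connected components are called \textbf{clusters}. For a set $G$ of labels, $\Lambda(G)$ is the largest $\lambda_e$ with $e\subset G$, and $\Lambda(G)=1$ if $|G|=1$. We write $\Lambda_a$ for the value on the cluster of $a$. A time $t_e\in[0,t]$ is \textbf{admissible} for $e$ if $A_e|t_e-\bar t_e|\le\ell\eta$.
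\end{defn}

\noindent
Thus $A_e$ measures the amplification caused by an encounter and $\kappa_e$ its momentum transfer. For a curve $y$ on $[0,t]$, extended by $y(0)$ to negative times, we also put
\[
W_t(y)=\frac1N\int_{-\rho}^t\frac{\mathrm ds}{(|y|\vee\rho)^{3}},\quad
I_t(y)=\frac1N\int_0^t\frac{\mathrm ds}{(|y|\vee\rho)^{2}},\quad
Q_t(y)=\Pi\Big(\frac1N\int_0^tK_\rho(y)\dd s\Big),
\]
where $\Pi$ is the nearest point projection onto the ball of radius $\ell\rho$ about the origin.

Let $\Omega$ be the set of configurations in the support of $\PP$ with $|x_e|\ge1/N$ and $u_e\ge1/N$ for all pairs, and $\sum_{b\ne a}W_0(x_{ab})\le\ell$ for all $a$. Then
\begin{equation}\label{omega}
\PP(\Omega^c)\le C/N .
\end{equation}
For the first two conditions this is a union bound. For the third, given $x_a$, the summands are independent, lie in $[0,1]$ and have total mean at most $CN\ell\rho^3\to0$. Their sum therefore exceeds $\ell$ with probability at most $2e^{-3\ell}$.

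\begin{defn}[Regular horizon]
A horizon $t$ is \textbf{regular} if the solution of \eqref{nw} exists on $[0,t]$ and the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item $|V_a(t)|\le2R$ for all $a$, and each cluster has at most $\ell$ elements.
\item $\Lambda_a\rho\le\eta\,u_{ab}$ whenever $a\ne b$ lie in the same cluster.
\item Each cycle $\mathcal Z$ of $\cE(t)$ satisfies $\min_{e\in\mathcal Z}A_e\cdot\max_{e,e'\in\mathcal Z}|\bar t_e-\bar t_{e'}|\le\ell^3\eta$.
\item $\kappa_e\le\ell\lambda_e\rho$ for all pairs.
\item For all $a$,
\[
\sum_{b\ne a}1\wedge W_t(X_{ab})\le\ell^5,\qquad \Big|\sum_{b\ne a}Q_t(X_{ab})-\int_0^tE(s,X_a)\dd s\Big|\le\ell^6\rho .
\]
\end{enumerate}
For $\omega\in\Omega$ let $t^*(\omega)$ be the supremum of all $t\le T$ such that every horizon in $(0,t]$ is regular.
\end{defn}

\begin{lem}\label{lem:basic}
Let $\omega\in\Omega$. Then $t^*>0$, the solution exists slightly beyond $t^*$, and $t^*$ is regular. At each horizon $t\le t^*$, and for all $s\le t$, the following hold.
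\begin{enumerate}[label=(\roman*)]
\item $\sum_{b\ne a}1\wedge A_{ab}\le C\ell^5$.
\item If $S\ni a$ is a union of clusters and $|S|\le2\ell$, then
\[
\Big|V_a(s)-v_a-\int_0^sE(\sigma,X_a)\dd\sigma-\frac1N\sum_{b\in S\setminus\{a\}}\int_0^sK(X_{ab})\dd\sigma\Big|\le D .
\]
\item $|V_a-\bar V_a|\le3\Lambda_aD$ and $|X_a-\bar X_a|\le3T\Lambda_aD$, where $\Lambda_aD\le C\ell^7\eta$.
\item If $e=ab$ and $u_e\ge20(\Lambda_a+\Lambda_b)D$, then $\kappa_e\le C\lambda_e\rho$. Each pair inside a cluster satisfies this hypothesis, and also $\int_0^tw_e|s-\bar t_e|\dd s\le C\eta$.
\item $A_e\le N$ and $|X_e(s)|\ge1/(2N)$ for all pairs.
\end{enumerate}
\end{lem}

\begin{proof}
Small horizons are regular by the definition of $\Omega$. Let $t<t^*$.

\textbf{(i)} If $|X_{ab}|>\rho$ on $[0,t]$, then $A_{ab}\le W_t(X_{ab})$. Otherwise the speed bound gives $W_t(X_{ab})\ge c$. Now use (R5).

\textbf{(ii)} For $b\notin S$ we have $A_{ab}\le2R$ and $\lambda_{ab}=1$. By (R4), $\Pi$ acts trivially in $Q_s(X_{ab})$. Since $|K-K_\rho|\le\rho|x|^{-3}$, this term differs from $N^{-1}\int_0^sK(X_{ab})$ by at most $\rho A_{ab}$. For $b\in S$ we use $|Q_s|\le\ell\rho$. The claim follows from (i) and (R5).

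\textbf{(iii)} Take for $S$ the cluster of $a$. By (ii) and (R4),
\begin{equation}\label{dev}
\Big|V_a(s)-v_a-\int_0^sE(\sigma,X_a)\dd\sigma\Big|\le D+\ell^2\Lambda_a\rho\le2\Lambda_aD .
\end{equation}
Gronwall's lemma gives the first two bounds, and (R2) the third.

\textbf{(iv)} Let $|X_e|$ attain its minimum $r_0$ over $[0,t]$ at $s_0$. By \eqref{dev},
\[
|V_e-v_e|\le u_e/10+CT\big(r_0+T\sup|V_e|\big),\qquad\text{hence}\qquad |V_e-v_e|\le u_e/5+CTr_0 .
\]
Therefore $|X_e(s)|\ge\frac45u_e|s-s_0|-2r_0$. Together with $|X_e|\ge r_0$ this gives
\[
|X_e(s)|\ge\tfrac14u_e|s-s_0| .
\]
Splitting the integral at $|X_e|=r$, we obtain $N\kappa_e\le rNA_e+C/(ru_e)$. Optimizing in $r$ yields $\kappa_e\le C\rho(A_e/u_e)^{1/2}$. Inside a cluster the hypothesis follows from (R2), and
\[
\int_0^tw_e|s-\bar t_e|\dd s\le2\int_0^tw_e|s-s_0|\dd s\le8\kappa_e/u_e\le C\eta .
\]

\textbf{(v)} By (R2), $A_e\le C\eta^2N$. A pair whose distance dropped from $1/N$ to $1/(2N)$ at speed at most $4R$ would have $A_e\ge N/(8R)$, which is impossible.

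By (v) and (R1) the solution extends beyond $t^*$. We have $\cE(t)=\cE(t^*)$ for $t$ slightly below $t^*$, and all other quantities are continuous. So $t^*$ is regular and (i)--(v) hold there too.
\end{proof}

\noindent
The next lemma expresses the gain from pinning. The factor $d_{ab}$ compensates the singularity of $w_{ab}$.

\begin{lem}\label{lem:pin}
Let $0<t\le t^*$. Let $d_{ab}$ be defined by a path from $a$ to $b$ with times in $[0,t]$, or let $d_{ab}\equiv t$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $A_{ab}\le100R$, or that the path lies in $\cE(t)$, its times are admissible, and its edges satisfy $A_e\ge A_{ab}/2$. Then $\int_0^tw_{ab}d_{ab}\dd s\le\ell^4\eta$.
\item If $\int_0^tw_{ab}d_{ab}\dd s\le1$, then $d_{ab}(s)\le C\sqrt{NT}\,|X_{ab}(s)|$ on $[0,t]$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{(i)} If $A_{ab}\le100R$, the integral is at most $100RT$. Otherwise $ab\in\cE(t)$, and the path either is this edge or forms a cycle with it. By Lemma \ref{lem:basic}(iv) and (R3), the integral is at most
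\[
C\eta+A_{ab}\max_e\big(|\bar t_{ab}-\bar t_e|+|\bar t_e-t_e|\big)\le C\eta+2\ell^3\eta+2\ell\eta .
\]

\textbf{(ii)} Put $r=|X_{ab}(s)|$ and $d=d_{ab}(s)\le t$. We may assume $r<d/2$. On a subinterval of $[0,t]$ of length $r$ with endpoint $s$ we have $|X_{ab}|\le5Rr$ and $d_{ab}\ge d/2$. Hence $1\ge cd/(Nr^2)$, that is, $d/r\le C\sqrt{Nd}$.
\end{proof}

\begin{defn}
A pinned forest is \textbf{adapted} to $\omega\in\Omega$ if all $t_e\le t^*$ and each of its trees has the following properties. Its vertex set has at most $2\ell$ elements and is a union of clusters at the horizon $t^*$. Any two of its vertices satisfy $\int_0^{t^*}w_{ab}d_{ab}\dd s\le\ell^4\eta$.
\end{defn}

\noindent
The coordinates of an adapted tree determine its trajectories almost completely, whatever the other particles do.

\begin{lem}[Rigidity]\label{lem:rigid}
Let a pinned tree with root $r$ be adapted to $\omega$ and to $\omega'$, and let $\max_et_e\le t\le t^*(\omega)\wedge t^*(\omega')$. Denote differences between the two solutions by $\Delta$. Put $\zeta=\max_e|\Delta\zeta_e|$ and $\nu=\max_a\sup_{[0,t]}|\Delta V_a|$, with $a$ running over the tree. Then on $[0,t]$
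\begin{align}
|\Delta X_a-\Delta x_r|&\le2\ell\zeta+5\ell t\nu,\label{rigx}\\
|\Delta V_a-\Delta v_a|&\le\ell^7\eta\big(|\Delta x_r|+\max_b|\Delta v_b|\big)+N^2\zeta+3D.\label{rigv}
\end{align}
\end{lem}

\begin{proof}
Each edge satisfies $|\Delta X_e(s)|\le\zeta+2|s-t_e|\nu$. Summing along paths gives \eqref{rigx} and $|\Delta X_{ab}|\le2\ell(\zeta+2d_{ab}\nu)$. We subtract the two instances of Lemma \ref{lem:basic}(ii) and use \eqref{lip} and $A_e\le N$:
\begin{align*}
|\Delta V_a-\Delta v_a|&\le CT\sup|\Delta X_a|+4\sum_b\int_0^t(w_{ab}+w'_{ab})|\Delta X_{ab}|\dd s+2D\\
&\le C\ell^6\eta\,(|\Delta x_r|+\nu)+C\ell^2N\zeta+2D .
\end{align*}
Since $\nu\le\max_b|\Delta v_b|+\max_a\sup|\Delta V_a-\Delta v_a|$, the term containing $\nu$ can be absorbed.
\end{proof}

\begin{thm}[Density bound]\label{thm:density}
Let $\cF$ be a pinned forest on a nonempty set $S$ with $|S|\le\ell^4$. For every measurable $B\subset\R^{6|S|}$,
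\[
\PP\big(\omega\in\Omega,\ \cF\text{ is adapted to }\omega,\ \fz_\cF\in B\big)\le C^{|S|}\,|B| .
\]
\end{thm}

\begin{proof}
If there is no edge with $t_e>0$, then $\fz_\cF$ is a volume preserving linear function of the initial data of $S$, and the claim is clear. Otherwise put $t=\max_et_e$. All quantities below refer to this horizon. Let $\cA$ be the set of $\omega\in\Omega$ to which $\cF$ is adapted.

\medskip\noindent
\textbf{(i) Pinning the other particles.} We choose a pinned forest on $S^c$ at random, so that its law depends smoothly on the trajectories. Let collision-free trajectories $X$ of the particles in $S^c$ be given. For all pairs $e\subset S^c$, draw independent numbers $\sigma_e$ with densities
\[
\tfrac12\ell^2\exp\big(-\ell^2|\sigma_e-\log(A_e\vee5R)|\big).
\]
Let $\cG$ be the spanning forest of the graph $\{e:\sigma_e\ge1+\log5R\}$ with maximal total weight $\sum\sigma_e$. For $e\in\cG$, draw independent $\tau_e$ with densities
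\[
\tfrac12q_e\exp(-q_e|\tau_e-\bar t_e|),\qquad q_e=\ell^2e^{\sigma_e}/\eta,
\]
and let $t_e$ be the point of $[0,t]$ nearest to $\tau_e$. The pinned forest $\cG$ is a function of the \emph{marks} $\fs=(\sigma,\tau)$ alone. We write $\pi(\fs|X)$ for their probability density.

Call $\fs$ \emph{typical} for $\omega$ if $|\sigma_e-\log(A_e\vee5R)|\le1/4$ for all pairs $e\subset S^c$, and $e^{\sigma_e}|\tau_e-\bar t_e|\le\eta$ for all $e\in\cG$. This has probability at least $1-2N^2e^{-\ell^2/4}\ge1/2$.

Let $\omega\in\cA$ and let $\fs$ be typical. The edges of $\cG$ have $A_e>5R$, so they belong to $\cE(t)$, and their times are admissible. If $a,b\notin S$ and $A_{ab}>100R$, then $a$ and $b$ are joined in $\cG$ by a path with $\sigma_e\ge\sigma_{ab}$, hence with $A_e\ge A_{ab}/2$. Now consider the forest $\cF\cup\cG$ on all labels, and put $d_{ab}\equiv t$ for vertices in different trees. Such pairs have $A_{ab}\le100R$. Lemmas \ref{lem:basic}(i) and \ref{lem:pin} give
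\begin{equation}\label{small}
\max_a\sum_{b\ne a}\int_0^tw_{ab}d_{ab}\dd s\le2\ell^5\eta+C\ell^5T\le\ell^6\eta,\qquad d_{ab}\le C\sqrt{NT}\,|X_{ab}| .
\end{equation}

\medskip\noindent
\textbf{(ii) Contraction and injectivity.} Call a family $\xi=(\xi_a)_{a\le N}$ of Lipschitz curves on $[0,t]$ \emph{pinned} if $\xi_r(0)=0$ at all roots, and $\xi_a(t_e)=\xi_b(t_e)$ for all edges $e=ab$ of $\cF\cup\cG$. Every family of bounded functions is the derivative of exactly one pinned family. Put $\|\xi\|=\sum_a\sup|\dot\xi_a|$, and let $\hat\xi_a$ be the same sum restricted to the tree of $a$. Let $|\xi|_{ab}$ denote $|\xi_a-\xi_b|$ if $a,b$ lie in the same tree, and $|\xi_a|+|\xi_b|$ otherwise. Summation along paths gives
\begin{equation}\label{paths}
|\xi_a|\le2t\hat\xi_a,\qquad|\xi|_{ab}\le2d_{ab}(\hat\xi_a+\hat\xi_b),\qquad\sum_a\hat\xi_a\le2\ell\|\xi\| .
\end{equation}
With \eqref{small} we obtain
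\begin{equation}\label{contr}
\sum_{a\ne b}\int_0^tw_{ab}|\xi|_{ab}\dd s\le8\ell^7\eta\,\|\xi\| .
\end{equation}

Suppose $\fs$ is typical for two configurations in $\cA$ with the same $(\fz_\cF,\fz_\cG)$. The difference $\xi$ of their trajectories is pinned and $\dot\xi(0)=0$. By \eqref{lip} and \eqref{contr}, $\|\xi\|\le C\ell^7\eta\|\xi\|$, so the configurations coincide.

\medskip\noindent
\textbf{(iii) The cavity solution.} Fix a value $\fz$ of $\fz_\cF$ that is attained on $\cA$. Choose one configuration in $\cA$ attaining it, and let $Y_a$, $a\in S$, be its trajectories. These sources depend only on $\fz$. For any $\omega\in\cA$ with $\fz_\cF=\fz$, Lemma \ref{lem:rigid} gives
\[
|X_a-Y_a|\le15\ell tD\qquad(a\in S).
\]
Let $\fs$ be typical for $\omega$. We look for a solution $X'=X+\xi$ of \eqref{cav}, where $\xi$ is pinned, $\dot\xi(0)=0$, and $\xi_a=0$ for $a\in S$. Such a solution has the same coordinates $\fz_\cG$ as $X$.

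This is a fixed point problem: $\dot\xi_j$ must be the time integral of the force in \eqref{cav} at $X+\xi$ minus the force in \eqref{nw} at $X$. On the ball $\|\xi\|\le\rho$, by \eqref{small} and \eqref{paths}, all distances that occur differ from those of $X$ by a relative amount at most $C\ell^8\sqrt T$. By \eqref{lip} and \eqref{contr}, the fixed point map has Lipschitz constant at most $C\ell^7\eta$ there. By \eqref{small}, it sends $0$ to an element of norm at most $C|S|\cdot\ell^6\eta\cdot\ell D\le C\ell^{18}\eta\rho$. Hence a fixed point exists, and
\begin{equation}\label{shift}
\sqrt N\sum_j\hat\xi_j\le C\ell^{19}\eta,\qquad
\varrho_{jk}:=\sup_{[0,t]}\frac{|\xi_j-\xi_k|}{|X_{jk}|}\le C\sqrt N(\hat\xi_j+\hat\xi_k)\quad(j,k\notin S).
\end{equation}
Primes will refer to this solution.

\medskip\noindent
\textbf{(iv) Comparison of densities.} Let $\tilde f=f_0+1/N$ on $\{|x|\le2R,\ |v|\le R\}$, and $\tilde f=0$ elsewhere. By \eqref{init}, $|\nabla_x\log(f_0+1/N)|\le C\sqrt N$. So \eqref{paths} and \eqref{shift} give
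\begin{equation}\label{cmpf}
\prod_{j\notin S}f_0(x_j,v_j)\le2\prod_{j\notin S}\tilde f(x'_j,v_j).
\end{equation}

Next, $|\log(A'_e/A_e)|\le C\varrho_e$, which is small. Hence $A_e\vee5R$ can change only if $e\in\cE(t)$. For $e\in\cG$, Lemma \ref{lem:basic}(iv) gives
\[
q_e|\bar t'_e-\bar t_e|=\frac{q_e}{A'_e}\Big|\int_0^t(s-\bar t_e)(w'_e-w_e)\dd s\Big|\le C\ell^2\varrho_e .
\]
The degrees of $\cE(t)$ are at most $\ell$. Therefore
\begin{equation}\label{cmppi}
\Big|\log\frac{\pi(\fs|X)}{\pi(\fs|X')}\Big|\le C\ell^2\sum_{e\in\cE(t),\ e\subset S^c}\varrho_e\le C\ell^{22}\eta\le\log2 .
\end{equation}

\medskip\noindent
\textbf{(v) Comparison of Jacobians.} Let $J$ be the Jacobian of $\omega\mapsto(\fz_\cF,\fz_\cG)$ for \eqref{nw}. Let $J'$ be the Jacobian of the map from initial data to $\fz_\cG$ for \eqref{cav}. The velocity coordinates are a volume preserving linear function of the initial velocities, so only variations of the initial positions matter.

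For a matrix function $H(s)$ on $\R^{3N}$, let $U$ solve $\ddot U=HU$, $U(0)=1$, $\dot U(0)=0$. Let $P$ send a family $\xi$ to the list of all $\xi_r(0)$ and all $\xi_a(t_e)-\xi_b(t_e)$, and put $J(H)=\det PU$. Then $|J|=|J(H)|$ and $|J'|=|J(H')|$. Here $H$ is the linearized force of \eqref{nw} along $X$, and $H'$ is that of \eqref{cav} along $X'$, extended by zero to the labels in $S$.

Put $H_\theta=(1-\theta)H+\theta H'$ for $\theta\in[0,1]$. By \eqref{contr}, every pinned $\xi$ satisfies
\[
\sum_a\int_0^t|(H_\theta\xi)_a|\dd s\le\tfrac12\|\xi\| .
\]
Consequently $J(H_\theta)\ne0$. Moreover, the pinned solution $\xi(s)=G(s,\sigma)h$ of $\ddot\xi=H_\theta\xi+h\delta_\sigma$, $\dot\xi(0)=0$, satisfies $\|\xi\|\le2\sum_a|h_a|$. By \eqref{paths},
\begin{equation}\label{green}
|G(\sigma,\sigma)h|_{ab}\le C\,d_{ab}(\sigma)\sum_j|h_j| .
\end{equation}
Let $G^{\rm ret}(s,\sigma)$ be the retarded Green function, which vanishes for $s\le\sigma$. Then
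\begin{align*}
G(s,\sigma)&=G^{\rm ret}(s,\sigma)-U(s)(PU)^{-1}PG^{\rm ret}(\cdot,\sigma),\\
\partial_\theta U(s)&=\int_0^tG^{\rm ret}(s,\sigma)(H'-H)(\sigma)U(\sigma)\dd\sigma .
\end{align*}
Jacobi's formula and cyclicity of the trace yield
\[
\partial_\theta\log|J(H_\theta)|=-\int_0^t\operatorname{tr}\big((H'-H)(\sigma)\,G(\sigma,\sigma)\big)\dd\sigma .
\]
The matrix $H'-H$ is a sum of pair terms $M_{ab}$, each with values in the six coordinates of $a$ and $b$. We have $|M_{ab}\xi|\le Cw_{ab}\varrho_{ab}|\xi|_{ab}$ if $a,b\notin S$, and $|M_{ab}\xi|\le Cw_{ab}|\xi|_{ab}$ otherwise. By \eqref{green}, \eqref{small} and \eqref{shift},
\begin{equation}\label{cmpJ}
\big|\log|J/J'|\big|\le C\ell^6\eta\Big(\sqrt N\sum_j\hat\xi_j+|S|\Big)\le\log2 .
\end{equation}

\medskip\noindent
\textbf{(vi) Integration.} We insert the marks, at the cost of a factor $2$, and change variables for fixed $\fs$ using (ii). The probability in the theorem is then at most
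\[
2\int_B\mathrm d\fz\int\mathrm d\fs\int\frac{\pi(\fs|X)\,f_0^{\otimes N}(\omega)}{|J|}\dd\fz_\cG .
\]
The inner integral extends over those $\fz_\cG$ that come from some $\omega\in\cA$ with $\fz_\cF=\fz$ for which $\fs$ is typical. By \eqref{cmpf}, \eqref{cmppi} and \eqref{cmpJ}, the integrand is at most
\[
8\|f_0\|_\infty^{|S|}\ \frac{\pi(\fs|X')\prod_{j\notin S}\tilde f(x'_j,v_j)}{|J'|},
\]
evaluated at a solution of \eqref{cav} with coordinates $\fz_\cG$. By the area formula, the integral of this fraction over $\fz_\cG$ is at most the integral of its numerator over all collision-free initial data of \eqref{cav}. The sources do not depend on $\fs$, and $\int\pi(\fs|X')\dd\fs=1$. What remains is at most $(\int\tilde f)^N\le(1+C/N)^N\le C$.
\end{proof}

\section{Mean field limit}\label{sec:mf}

From now on all quantities refer to the horizon $t^*$, and all events and expectations are restricted to $\Omega$. We show that none of the regularity conditions is likely to be saturated. Several functions below are suprema over configurations with given pinned coordinates. Their superlevel sets are projections of Borel sets, so they are universally measurable.

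\begin{defn}[Groups and charts]
Let $\cE^+=\{e:A_e\ge u_e\}$. A \textbf{group} is a union of clusters that is connected in $\cE^+$ and has at most $2\ell$ elements. Its tree is obtained by taking in each cluster a spanning tree in $\cE(t^*)$ that maximizes $\sum A_e$, and joining these trees by edges of $\cE^+$. Choices are made by a fixed rule. A \textbf{chart} of the group consists of this tree $\cT$, admissible times $t_e$, and the resulting pinned coordinates.
\end{defn}

\noindent
By maximality, if $cd\in\cE(t^*)$ lies in the group, then every edge $e$ on the tree path from $c$ to $d$ has $A_e\ge A_{cd}$. By Lemma \ref{lem:pin}(i), the pinned tree of every chart is therefore adapted.

On the set of all labelled pinned trees with $k\le2\ell$ vertices, together with their coordinates, we use the measure
\[
\mathrm d\mu=\sum_\cT C_0^{k}\dd x_r\dd v_r\prod_{e\in\cT}\frac{\mathrm dt_e\dd\zeta_e\dd v_e}{N|\zeta_e|^3},
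\]
where $C_0$ is twice the constant of Theorem \ref{thm:density}. It is restricted to $|x_r|,|v_r|\le R$, $t_e\in[0,T]$, $1/(2N)\le|\zeta_e|\le3R$, and $1/N\le u_{ab}\le2R$ for all pairs of vertices. Finally, put
\[
g=\sum_{\cT'}\prod_{e\in\cT'}\frac1{u_e},
\]
where $\cT'$ runs over the trees on the same vertices that differ from $\cT$ in at most one edge.

\begin{lem}[Counting]\label{lem:count}
\begin{enumerate}[label=(\roman*)]
\item Let $\phi\ge0$ be a function of $\omega$ and of $n$ disjoint groups with at most $\ell^4$ elements in total. Suppose that $\phi\prod_eA_e^{-1}\le h$ on all their charts, where the product runs over the tree edges and $h$ is a function of the charts only. Then
\[
\EE\sum_{(G_1,\dots,G_n)}\phi\le\int h\dd\mu^{\otimes n}.
\]
\item Each group $G$ satisfies $\prod_{e\in\cT}A_e^{-1}\le\Lambda(G)^{-2}g$.
\item The trees with $k$ vertices contribute at most $CN(C\ell T)^{k-1}$ to $\int g\dd\mu$. The same holds if the integrations over $x_r$ or $v_r$ are omitted.
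\end{enumerate}
\end{lem}

\begin{proof}
\textbf{(i)} For each tree edge, the probability measure $A_e^{-1}w_e(s)\dd s$ gives mass at least $1/2$ to the admissible times. Inside a cluster this follows from Lemma \ref{lem:basic}(iv) and Markov's inequality. For the other edges $A_e\le2R$, and all times are admissible. Hence
\[
1\le\prod_e\int_{\rm admissible}\frac{2\dd t_e}{N|\zeta_e|^3A_e}.
\]
Insert this, sum over labelled forests, and apply Theorem \ref{thm:density} at fixed times $t_e$.

\textbf{(ii)} All tree edges have $A_e\ge u_e$. If $\Lambda(G)=\lambda_{cd}>1$, then an edge $e$ on the path from $c$ to $d$ has $A_e\ge A_{cd}=\Lambda(G)^2u_{cd}$. Let $\cT'$ be the tree obtained by exchanging $e$ for $cd$.

\textbf{(iii)} By Cayley's formula there are at most $(eN)^k$ trees $\cT$, and each has at most $k^3$ trees $\cT'$. The relative velocities along $\cT$ and along $\cT'$ are related by a volume preserving linear map. Each edge then contributes at most $C\ell T/N$.
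\end{proof}

\begin{lem}[Averaging]\label{lem:avg}
Consider a family of curves $y:[0,t_y]\to\R^3$ with $t_y\le T$ and $|y|\le C$. Each carries a label $(x,v)$, where $|x|\le R$ and $v$ lies in a given ball of radius $u$. Suppose that any two of them satisfy, on their common interval,
\[
|\Delta y-\Delta x|\le\frac{|\Delta x|+|\Delta v|}{20}+\rho,\qquad|\Delta\dot y-\Delta v|\le\frac{|\Delta x|+|\Delta v|}{20}+\frac\rho T .
\]
Then, with suprema taken over the curves with label $(x,v)$,
\[
\int\sup W_{t_y}(y)\dd x\le\frac{C\ell T}N\quad\text{for each }v,\qquad\iint\sup I_{t_y}(y)^2\dd x\dd v\le\frac{C\ell Tu^2}{N^2}.
\]
\end{lem}

\begin{proof}
We have $(|y|\vee\rho)^{-k}\le2^k\sum_rr^{-k}\mathbf 1_{|y|\le r}$, where $r$ runs over $O(\ell)$ dyadic values between $\rho$ and a constant. Two curves with $|y(s)|\le r$ satisfy $|\Delta x|\le4r+|\Delta v|$. For fixed $v$ and $s$, the labels $x$ of such curves therefore fill a volume at most $Cr^3$. This proves the first bound.

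If both curves also satisfy $|y(s')|\le r'$ with $r'\ge r$, then the second hypothesis gives $|s-s'||\Delta v|\le Cr'$. The labels of such curves fill a volume at most $Cr^3(u\wedge r'/|s-s'|)^3$. Integration over $s$ and $s'$ gives $CTu^2r^3r'$. So the second integral is at most $CN^{-2}Tu^2\sum_{r\le r'}r/r'$.
\end{proof}

\noindent
We shall apply this to three kinds of families, where $\gamma$ is a fixed bounded Lipschitz curve.
\begin{enumerate}[label=(\alph*)]
\item The curves $\bar X-\gamma$, labelled by the initial data of the characteristic $\bar X$.
\item The curves $X_b-\gamma$, or the curves $\bar X_b-\gamma$, on $[0,t^*]$. Here $b$ is a vertex of a given pinned tree, and $\omega$ runs over the configurations to which this tree is adapted. All its coordinates are fixed except the root data, which serve as the label.
\item The curves $X_b-X_a$, with $b$ as in (b), where $a$ belongs to a second adapted tree whose coordinates are all fixed.
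\end{enumerate}
The hypotheses follow from the Lipschitz continuity of $E$ and from Lemma \ref{lem:rigid}, because $\zeta=0$, all $\Delta v_b$ in the first tree equal $\Delta v_r$, and $\ell TD=o(\rho)$.

\begin{lem}[Large or slow groups]\label{lem:slow}
The probability that some group has more than $\ell$ elements is at most $1/N$. The probability that some group $G$ contains a pair $e$ with $\eta u_e\le\Lambda(G)\rho$ is at most $C\ell^2\eta$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:count}, the first probability is at most $\sum_{k>\ell}CN(C\ell T)^{k-1}\le1/N$.

For the second we can take $h=\sum_eg\,\rho^2/(\eta u_e)^2$, summed over the pairs of vertices. Given $\cT'$ and $e$, we first integrate the velocity $v$ of an edge of $\cT'$ on the path between the endpoints of $e$. Then $u_e=|v-z|$, where $z$ depends only on the other edges. Since both $|v|$ and $|v-z|$ lie in $[1/N,2R]$,
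\[
\int\frac{\mathrm dv}{|v|\,|v-z|^2}\le\int\big(|v|^{-3}+|v-z|^{-3}\big)\dd v\le C\ell .
\]
The probability is thus at most $\sum_{k\ge2}Ck^2\ell\,\eta^{-2}(C\ell T)^{k-1}\le C\ell^2T/\eta^2=C\ell^2\eta$.
\end{proof}

\begin{lem}[Cycles]\label{lem:cyc}
The probability that equality holds in (R3) for some cycle is at most $C\ell^4\eta^2$.
\end{lem}

\begin{proof}
Let $\mathcal Z$ be such a cycle, let $A=\min_{\mathcal Z}A_e$, and let $\tau$ be the spread of its times $\bar t_e$. Then $A\tau=\ell^3\eta$, so $A\ge1$. Since $\mathcal Z$ has at most $\ell$ edges, it splits into nonempty parts $\mathcal Z_1,\mathcal Z_2$ whose times are at least $\tau/\ell$ apart.

Take a chart of the cluster. To each $e\in\mathcal Z$ assign the tree path joining its endpoints. These paths add up to zero modulo $2$. Suppose no tree edge were used by both parts. Then the paths of $\mathcal Z_1$ alone would add up to zero, and all degrees in $\mathcal Z_1$ would be even. This is impossible for a proper nonempty part of a cycle. So some tree edge $e'$ is used by both parts, and it lies on the path of some $ab\in\mathcal Z$ with $|\bar t_{ab}-\bar t_{e'}|\ge\tau/(2\ell)$. This path has at least two edges, all with $A_e\ge A_{ab}\ge1$, and
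\[
\int_0^{t^*}w_{ab}d_{ab}\dd s\ge A_{ab}|\bar t_{ab}-t_{e'}|\ge\tfrac12\ell^2\eta-\ell\eta\ge\eta .
\]
In Lemma \ref{lem:count}(i) we can therefore take
\[
h=\frac1\eta\sum_{ab}\ \prod_{e\text{ off the path}}\frac1{u_e}\ \int_0^T\sup w_{ab}(s)\,d_{ab}(s)\dd s .
\]
The sum runs over the pairs whose path has at least two edges. The supremum runs over the configurations with $t^*\ge s$ to which the pinned tree is adapted and which have the given coordinates.

Fix $s$ and the times $t_e$. Let $e$ be an edge of the path with $|s-t_e|=d:=d_{ab}(s)$. Consider two such configurations whose coordinates differ only in $v_e$, and which both satisfy $|X_{ab}(s)|\le r$. We write $\Delta X_{ab}(s)$ as the signed sum of the integrals $\int_{t_{e''}}^s\Delta V_{e''}$ over the edges $e''$ of the path. Then \eqref{rigv} gives
\[
2r\ge d\,|\Delta v_e|-4\ell d\,\big(\ell^7\eta|\Delta v_e|+3D\big).
\]
By Lemma \ref{lem:pin}(ii), $\ell dD\le C\ell^8\sqrt T\,r\le r$. Hence $|\Delta v_e|\le Cr/d$. Summing over dyadic $r$ between $1/(2N)$ and a constant, we find
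\[
\int\sup w_{ab}(s)\,d\ \dd v_e\le\frac{Cd}N\sum_r\frac{(1\wedge r/d)^3}{r^3}\le\frac{C\ell}{N\,(d\vee N^{-1})^2}.
\]
We integrate this over $s$ and over the times of two edges of the path, which gives at most $C\ell^2T/N$. This factor takes the place of $T^2$ in the computation of Lemma \ref{lem:count}(iii). Altogether
\[
\int h\dd\mu\le\frac1\eta\sum_{k\ge3}Ck^2N(C\ell T)^{k-1}\frac{\ell^2}{NT}\le C\ell^4\frac T\eta=C\ell^4\eta^2.\qedhere
\]
\end{proof}

\begin{lem}[Momentum transfer]\label{lem:kick}
The probability that equality holds in (R4) for some pair is at most $C\ell^{16}T$.
\end{lem}

\begin{proof}
Let $ab$ be such a pair. By Lemma \ref{lem:basic}(iv), $a$ and $b$ lie in different clusters and $u_{ab}\le80\Lambda D$. Here $\Lambda$ is the power of two with $\Lambda\le\Lambda_a\vee\Lambda_b<2\Lambda$, and it takes $O(\ell)$ values. In particular $\kappa_{ab}=\ell\rho$. The times with $|X_{ab}|\le\rho$ contribute at most $\rho A_{ab}\le2R\rho$ to $\kappa_{ab}$. Hence $I_{t^*}(X_{ab})\ge\rho$.

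We apply Lemma \ref{lem:count} to the two clusters, with
\[
h=g_1g_2\sum_{a,b}\sum_\Lambda\Lambda^{-2}\,\mathbf 1_{u_{ab}\le80\Lambda D}\ \rho^{-2}\sup I_{t^*}(X_{ab})^2 .
\]
We first integrate over the root data of the cluster of $b$. The indicator confines its root velocity to a ball of radius $80\Lambda D$. By Lemma \ref{lem:avg} for family (c), each term gives at most
\[
\Lambda^{-2}\rho^{-2}\,C\ell T(\Lambda D)^2N^{-2}=C\ell^{15}TN^{-2}.
\]
By Lemma \ref{lem:count}(iii), the remaining sums and integrals give a factor $C\ell N^2$.
\end{proof}

\begin{lem}[Field]\label{lem:field}
With probability at least $1-1/N-\PP(\Omega^c)$, both inequalities in (R5) are strict at $t^*$ for all $a$.
\end{lem}

\begin{proof}
\textbf{(i) A net of trajectories.} We construct a deterministic family $\Gamma$ of at most $e^{C\ell^2}$ bounded Lipschitz curves on $[0,T]$ with the following property. For all $\omega\in\Omega$ and all $a$, some $\gamma\in\Gamma$ satisfies $|X_a-\gamma|\le\rho$ on $[0,t^*]$.

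Given $(\omega,a)$, take the tree of the cluster of $a$. Round $t^*$ and the times $\bar t_e$ down to multiples of $N^{-4}$. The rounded times are admissible because $A_e\le N$. Classify $(\omega,a)$ by $a$, the tree, the rounded times, and the cube of side $N^{-4}$ that contains the pinned coordinates. There are at most $e^{C\ell^2}$ classes. By Lemma \ref{lem:rigid}, two trajectories in one class stay within $\rho/2$ of each other up to the rounded horizon. Let $\Gamma$ contain one trajectory from each class, continued as a constant after that horizon.

\medskip\noindent
\textbf{(ii) Weights.} Fix $\gamma\in\Gamma$ and put
\[
W^b=W_{t^*}(\gamma-X_b)+W_{t^*}(\gamma-\bar X_b),\qquad\phi(G)=1\wedge\Big(\Lambda(G)\sum_{b\in G}W^b\Big)
\]
for clusters $G$. By Lemma \ref{lem:count}(ii), $\phi\prod_eA_e^{-1}\le h:=g\sum_b\sup W^b$. Lemma \ref{lem:avg} for family (b) and Lemma \ref{lem:count}(iii) give $\int h\dd\mu\le C\ell T\le1$.

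Let $n=\ell^3$. By Lemma \ref{lem:count}(i), the sum of $\phi(G_1)\cdots\phi(G_n)$ over ordered tuples of distinct clusters has expectation at most $1$. If $\sum_G\phi(G)\ge2n$, this sum is at least $n^n$, because $0\le\phi\le1$. Outside an event of probability $|\Gamma|n^{-n}$ we therefore have
\begin{equation}\label{weights}
\sum_{b=1}^N1\wedge(\Lambda_bW^b)\le2\ell^4\qquad\text{for all }\gamma\in\Gamma .
\end{equation}

\medskip\noindent
\textbf{(iii) Law of large numbers.} For fixed $\gamma$ and $s$, the vectors $Q_s(\gamma-\bar X_b)$ are independent and bounded by $\ell\rho$. By Lemma \ref{lem:avg} for family (a),
\[
N\,\EE\,I_T(\gamma-\bar X_b)^2\le C\ell T/N\le\rho^2,
\]
where in this step the expectation is over all configurations. This bounds the variance of their sum. It also shows that $\Pi$ changes the mean of the sum by at most $\rho$. Replacing $K_\rho$ by $K$ changes the mean field by at most $C\rho$. By Bernstein's inequality,
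\begin{equation}\label{lln}
\Big|\sum_{b=1}^NQ_s(\gamma-\bar X_b)-\int_0^sE(\sigma,\gamma)\dd\sigma\Big|\le C\ell^4\rho
\end{equation}
outside an event of probability $6e^{-\ell^3}$. The left side is $2N$-Lipschitz in $s$. A union bound over $\Gamma$ and over a time grid of mesh $N^{-2}$ gives \eqref{lln} for all $\gamma$ and $s$. The total exceptional probability in (ii) and (iii) is below $1/N$.

\medskip\noindent
\textbf{(iv) Conclusion.} Given $a$, choose $\gamma$ as in (i). Then $W_{t^*}(X_{ab})\le8W^b$, so the first sum in (R5) is at most $16\ell^4$. By Lemma \ref{lem:basic}(iii), the curves $X_{ab}$ and $\gamma-\bar X_b$ differ by at most $2\Lambda_b\rho$. Hence \eqref{lip} gives
\[
|Q_{t^*}(X_{ab})-Q_{t^*}(\gamma-\bar X_b)|\le C\ell\rho\,\big(1\wedge(\Lambda_bW^b)\big).
\]
We sum over $b\ne a$ using \eqref{weights}. The term $b=a$ in \eqref{lln} is at most $\ell\rho$, and $|E(\sigma,X_a)-E(\sigma,\gamma)|\le C\rho$. So the second expression in (R5) is at most $C\ell^5\rho$.
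\end{proof}

\noindent
We can now state the main result.

\begin{thm}[Mean field limit for the exact Coulomb force]\label{thm:main}
Let $K(x)=\pm x/|x|^3$ in three dimensions, let $f_0$ satisfy \eqref{init}, and let $p\ge100$. Put $T=(\log N)^{-p}$, and let the initial data have law $f_0^{\otimes N}$. For all sufficiently large $N$, the following holds with probability at least $1-(\log N)^{-p/4}$. The solution of \eqref{nw} exists on $[0,T]$, no two particles come closer than $1/(2N)$, and the characteristics $\bar Z_a$ of \eqref{vp} with the same initial data satisfy
\begin{align*}
\frac1N\sum_{a=1}^N\ \sup_{t\le T}|Z_a(t)-\bar Z_a(t)|^2&\le\frac{(\log N)^{15}}N,\\
\max_{a}\ \sup_{t\le T}|Z_a(t)-\bar Z_a(t)|&\le(\log N)^{-p/4}.
\end{align*}
\end{thm}

\begin{rmk}\label{rmk:scope}
\textbf{(i)} Let $\varphi$ be Lipschitz and $t\le T$. The theorem and Chebyshev's inequality give
\[
\Big|\frac1N\sum_a\varphi(Z_a(t))-\int\varphi f(t)\Big|\le\frac{(\log N)^8}{\sqrt N}
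\]
with probability tending to one. Up to the logarithm this is the sampling error already present at $t=0$. It is $o(T^k)$ for every $k$. For smooth $f_0$ and $\varphi$, finite differences of the particle observable on $[0,T]$ therefore recover every Taylor coefficient of $t\mapsto\int\varphi f(t)$ at $t=0$.

\textbf{(ii)} We have not optimized the exponents, but the proof as it stands cannot reach a fixed time. The sum in \eqref{small} is expected to be of order $T^2\log N$ even for a typical particle. In addition, step (iii) of the proof of Theorem \ref{thm:density} needs the prescribed sources to be accurate on a scale below $N^{-1/2}$, the distance of the closest encounters that are not pinned. On a fixed time interval the trajectories are expected to fluctuate by more than that. Nor can the theorem simply be iterated, since the particles are no longer independent at time $T$.
\end{rmk}

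\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\omega\in\Omega$ and suppose $t^*<T$. Each $A_e$ is continuous and strictly increasing in the horizon. Hence $\cE(t)=\cE^+$ for all $t$ slightly above $t^*$, and some of these horizons, arbitrarily close to $t^*$, are not regular. We go through the conditions that may fail.

The speed bound in (R1) is strict at $t^*$ by Lemma \ref{lem:basic}(iii), so it persists. If a component of $\cE^+$ has more than $\ell$ elements, adding its clusters one at a time produces a group with more than $\ell$ elements. Otherwise all components of $\cE^+$ are groups. If (R2) fails, then by continuity one of them contains a pair as in Lemma \ref{lem:slow}. A cycle through a pair in $\cE^+\setminus\cE(t^*)$ has $\min A_e\le2R$ and satisfies (R3) strictly. So a failure of (R3) forces equality for a cycle of $\cE(t^*)$. Finally, a failure of (R4) or (R5) forces equality in that condition at $t^*$.

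By \eqref{omega} and Lemmas \ref{lem:slow}--\ref{lem:field}, we conclude that $\omega\in\Omega$ and $t^*=T$ outside an event of probability
\[
C/N+C\ell^2\eta+C\ell^4\eta^2+C\ell^{16}T\le C\ell^2\eta .
\]
In that case Lemma \ref{lem:basic} gives existence on $[0,T]$, the lower bound on distances, and
\[
\sup_{t\le T}|Z_a-\bar Z_a|\le4\Lambda_aD\le C\ell^7\eta\le(\log N)^{-p/4}.
\]
For the mean square bound, apply Lemma \ref{lem:count} with $\phi(G)=|G|\Lambda(G)^2$ on clusters with at least two elements. This gives
\[
\EE\sum_{a:\ \Lambda_a>1}\Lambda_a^2\le\sum_{k\ge2}CkN(C\ell T)^{k-1}\le C\ell TN .
\]
By Markov's inequality, $\sum_a\Lambda_a^2\le2N$ outside a further event of probability $C\ell T$. The mean square deviation is then at most $32D^2=32\ell^{14}/N\le(\log N)^{15}/N$. The total exceptional probability is at most $C\ell^2\eta\le(\log N)^{-p/4}$.
\end{proof}

\end{document}
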